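\documentclass[11pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,natbib,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Posterior consistency and the threshold for parametric rates in stochastic block models with bounded mean degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the estimation of the parameters of a general stochastic block model from one graph with $n$ vertices and bounded mean degree.
We first prove that the maximum likelihood estimator and the posterior distribution converge at rate $n^{-1/2}$ as soon as the edge density exceeds the threshold at which every two communities can be told apart better than by chance.
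We then show that no estimator attains this rate, locally uniformly, below that threshold.
Above it we also estimate the number of communities consistently, without an upper bound.
We finally treat several families of models. For the planted partition model and for all models with two communities, the threshold is the information-theoretic threshold for weak recovery.
\end{abstract}

\section{Introduction}

The stochastic block model (SBM) of \citet{HLL83} is a standard model for networks with communities. Each of $n$ vertices carries a hidden label, drawn from a distribution $p$ on a finite set. Given the labels, two vertices with labels $a$ and $b$ are joined with probability $W_{ab}/n$, independently of the other pairs. Only the graph is observed. We keep $W$ fixed as $n$ grows, so that the mean degree is bounded. A positive fraction of the labels is then misclassified by any method, and plugging estimated labels into the complete likelihood is no longer justified.

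Likelihood theory for SBMs has been developed for growing degrees. Consistency of maximum likelihood was studied by \citet{CDP12} for dense graphs, and \citet{BCCZ13} prove asymptotic normality when the mean degree is much larger than $\log n$. Growing degrees are also required by \citet{PV18} for Bayesian recovery of the labels, and by \citet{WB17} and \citet{CL20} for likelihood-based selection of the number of communities.

For bounded degrees, \citet{DKMZ11} proposed to learn $(p,W)$ by maximizing the likelihood, and analysed this method by nonrigorous arguments from statistical physics. Rigorous results concern other estimators and particular regimes. The moment method of \citet{BCL11} counts small trees, and these counts cannot separate communities when all mean degrees are equal. For two symmetric communities, \citet{MNS15} obtain a consistent estimator from cycle counts above the Kesten--Stigum threshold. Spectral methods estimate the part of the model carried by the eigenvalues above that threshold, see \citet{BLM18}, \citet{LL22} and \citet{ALS23}. Communities can however be recovered below it, see \citet{BMNN16}, \citet{CKPZ18} and \citet{AS18}; the last paper also discusses learning in the region covered by its bounds. For models with equal mean degrees, \citet{MSS25} relate weak recovery to testing against an Erd\H os--R\'enyi graph. The condition under which the parameters of a general sparse SBM can be learned is one of the open problems in the survey of \citet{Ab18}.

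We answer this question for estimation at the parametric rate, up to one critical value of the edge density. The condition is that every two communities can be weakly separated. In Section \ref{T} we prove that it is sufficient, and that maximum likelihood and Bayesian procedures attain the rate, see Theorem \ref{main}. No spectral condition is needed, and $W$ may be singular. We know of no earlier proof that these procedures are even consistent for bounded degrees. In Section \ref{C} we prove that the condition is necessary, see Theorem \ref{converse}, and in Section \ref{O} we estimate the number of communities. Section \ref{E} makes the condition more explicit and gives a polynomial-time reduction from estimation to weak recovery.

The method comes from the work of \citet{Ve15} on hidden Markov models. There, a ratio of two sums over hidden configurations is controlled by the ratios of their terms. Tests are built from the law of a few neighbouring observations, and identifiability and compactness lead from this law to the parameter. In an SBM the local law of the graph may reveal only the mean degree. We therefore use most of the edges to construct informative observations at the vertices, and apply the method to the remaining edges.

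Proofs are deferred to Appendices \ref{key} and \ref{other}.

\section{Settings and main Theorem}

\subsection{Notations}

Fix $q\ge2$ and $M>0$, and write $[n]=\{1,\dots,n\}$. Let $\Theta=\Theta_q$ be the set of pairs $\theta=(p,W)$, where $p$ is a probability vector on $[q]$ and $W$ is a symmetric $q\times q$ matrix with entries in $[0,M]$. The coordinates $\theta_j$ of $\theta$ are the $p_a$ and the $W_{ab}$, $a\le b$. To account for label switching, $d(\theta,\theta')$ denotes the minimum of $\max_j|\theta_j-\theta''_j|$ over the parameters $\theta''$ obtained from $\theta'$ by permuting the labels.

Under $\PP_\theta$, the labels $\sigma_1,\dots,\sigma_n$ are independent with law $p$. Given $\sigma$, the pairs $uv$ of distinct vertices are edges of $G$ independently, with probabilities $W_{\sigma_u\sigma_v}/n$. We write
$$P_\theta(s,g)=\PP_\theta(\sigma=s,\,G=g),\qquad L_\theta(g)=\sum_{s\in[q]^n}P_\theta(s,g),\qquad L_\theta=L_\theta(G).$$
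A maximum likelihood estimator $\hat\theta_n$ is a maximizer of $L_\theta$ over $\Theta$. For a prior $\pi$ on $\Theta$, the posterior $\pi(d\theta\,|\,G)$ is proportional to $L_\theta\,\pi(d\theta)$. The true parameter $\theta^*$ is always assumed to satisfy $p^*_a>0$ and $0<W^*_{ab}<M$ for all $a,b$.

For $\psi:[q]\to\mathbb R$, define
$$\rho_n(\theta,\psi)=\max_x\ \EE_\theta\Big|\frac1n\sum_{v=1}^n\psi(\sigma_v)\,x_v(G)\Big|,$$
where $x$ ranges over all maps from graphs to $[0,1]^n$. The map may depend on $\theta$ and need not be efficiently computable. Randomizing it does not increase the maximum. By convexity, $x(G)$ may be taken to be the indicator of a set of vertices.

For positive $p$, let $\chi_{ab}=\one_a/p_a-\one_b/p_b$. Up to $o(1)$, $\rho_n(\theta,\chi_{ab})$ is the largest expected gap between the fractions of the communities $a$ and $b$ that lie in a set computed from $G$. This is the quantity with which \citet{AS18} define weak recovery.

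For $t>0$ let $t\theta=(p,tW)$, enlarging $M$ when necessary. Since edges can be deleted at random, $\rho_n(t\theta,\psi)$ is nondecreasing in $t$. We define the \emph{separation threshold} and the \emph{weak recovery threshold} by
\begin{align*}
t_s(\theta)&=\inf\big\{t>0:\ \liminf_n\min_{a\ne b}\rho_n(t\theta,\chi_{ab})>0\big\},\\
t_w(\theta)&=\inf\big\{t>0:\ \liminf_n\max_{a\ne b}\rho_n(t\theta,\chi_{ab})>0\big\},
\end{align*}
with $\inf\emptyset=\infty$.

An event or an estimator is called \emph{observable} if it depends only on $G$ and on auxiliary variables that are independent of $(\sigma,G)$ and have a fixed law. A \emph{direction} is a vector $h$ such that $\theta^*+\epsilon h\in\Theta$ for small $\epsilon$. The letters $c,C$ denote positive constants that do not depend on $n$ and may change from line to line. We always take $n$ large enough.

\subsection{Main Theorem}\label{T}

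We use two assumptions, the second of which concerns only the prior.

\medskip
(A1) $t_s(\theta^*)<1$.

\medskip
(A2) The prior $\pi$ has a Lebesgue density on $\Theta$ which is bounded, and bounded away from zero near $\theta^*$.

\begin{theorem}\label{main}
Assume (A1).
\begin{enumerate}[label=\alph*)]
\item There are $c,C>0$ with the following property. For every direction $h$ and every $R>0$, with $\theta_n=\theta^*+h/\sqrt n$, the event
\begin{equation}\label{quad}
L_\theta\le e^{-cn\,d(\theta,\theta_n)^2}L_{\theta_n}\quad\text{for all }\theta\in\Theta\text{ with }\sqrt n\,d(\theta,\theta_n)\ge R
\end{equation}
has $\PP_{\theta_n}$-probability at least $1-Ce^{-cR^2}-o(1)$. In particular,
$$\limsup_n\PP_{\theta_n}\big(\sqrt n\,d(\hat\theta_n,\theta_n)\ge R\big)\le Ce^{-cR^2}.$$
\item If $\theta^*$ is in the support of $\pi$, then $\pi(d(\theta,\theta^*)>\epsilon\,|\,G)\to0$ in $\PP_{\theta^*}$-probability for all $\epsilon>0$.
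\item If (A2) holds, then $\pi(\sqrt n\,d(\theta,\theta^*)>R_n\,|\,G)\to0$ in $\PP_{\theta^*}$-probability for all $R_n\to\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
Assumption (A1) asks only that someone who knows $\theta^*$ can gain a small advantage, with a small positive probability, for each pair of communities separately. The estimators in Theorem \ref{main} use neither $\theta^*$ nor the maps that achieve this advantage.
\end{remark}

The proof follows the testing approach to posterior convergence, see \citet{GGV00}. It has two ingredients. The first is a term-by-term comparison of likelihoods, as in \citet{Ve15}, carried out at the scale $n^{-1/2}$ and up to the boundary of $\Theta$.

\begin{lemma}\label{ratio}
Let $K\ge1$, and let $\theta'\in\Theta$ have all its coordinates at least $1/(Kn)$. Let $B$ be a nonempty set of $\theta\in\Theta$ such that $|\theta_j-\theta'_j|\le K(\theta'_j/n)^{1/2}$ for all $j$. Then
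$$\EE_{\theta'}\Big[\sup_{\theta\in B}\frac{P_\theta(\sigma,G)^2}{P_{\theta'}(\sigma,G)^2}\Big]\le C,$$
where $C$ depends only on $K,q,M$. Consequently, for every $\theta^\circ\in\Theta$ and every observable event $E$,
\begin{equation}\label{transfer}
\EE_{\theta^\circ}\Big[\one_E\sup_{\theta\in B}\frac{L_\theta}{L_{\theta^\circ}}\Big]\le C\,\PP_{\theta'}(E)^{1/2}.
\end{equation}
\end{lemma}

The second ingredient provides the tests. It is an estimator that comes with a certificate. The certificate is issued with high probability under $\theta^*$, and it is rarely misleading under any parameter.

\begin{proposition}\label{pilot}
Assume (A1). There exist an observable event $\mathcal C_n$ and an observable estimator $\tilde\theta_n$ such that $\PP_{\theta^*}(\mathcal C_n)\to1$ and, for all $R>0$,
$$\sup_{\theta\in\Theta}\PP_\theta\big(\mathcal C_n,\ \sqrt n\,d(\tilde\theta_n,\theta)\ge R\big)\le Ce^{-cR^2}.$$
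\end{proposition}

To build them, we use most of the edges to select a set $S$ of vertices. In a fresh part of the edges, we count the neighbours that each vertex has in $S$. Under every parameter these counts behave like Poisson emissions from the hidden labels, and a Hankel determinant certifies that their $q$ means are distinct. The joint law of the counts at the two ends of a further fresh edge then identifies $W$. The selection of $S$ uses $\theta^*$, which is harmless because $\tilde\theta_n$ appears only in the proof.

Splitting the edges, and selecting from a list by means of held-out edges, are known devices, see \citet{HS17} and \citet{DHSS25}. Our list comes from the blowing-up idea of \citet{AGK76}. Hankel determinants are used for mixtures by \citet{Li89}, and related Vandermonde arguments for SBMs appear in \citet{BCL11} and \citet{CDP12}.

\subsection{Necessity of the condition}\label{C}

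Say that the parameter is \emph{$\sqrt n$-estimable at $\theta^*$} if some observable estimators $T_n$ satisfy
$$\lim_{R\to\infty}\ \sup_h\ \limsup_n\ \PP_{\theta^*+h/\sqrt n}\big(\sqrt n\,d(T_n,\theta^*+h/\sqrt n)\ge R\big)=0.$$
The supremum over directions excludes estimators such as $T_n=\theta^*$.

\begin{theorem}\label{converse}
Assume that $t_s(\theta^*)>1$. There exist a direction $h\ne0$ and a subsequence along which, for every $H>0$, the total variation distance between the laws of $G$ under $\theta^*$ and $\theta^*+Hh/\sqrt n$ tends to zero.

Hence the parameter is $\sqrt n$-estimable at $\theta^*$ if $t_s(\theta^*)<1$, and it is not if $t_s(\theta^*)>1$.
\end{theorem}

The rate in Theorem \ref{main} cannot be improved, because $\PP_{\theta^*+h/\sqrt n}$ is contiguous to $\PP_{\theta^*}$ by Lemma \ref{ratio}.

\begin{remark}
We do not treat the critical case $t_s(\theta^*)=1$ or the limit law of $\hat\theta_n$. Moreover, Theorem \ref{converse} does not exclude consistent estimation at a slower rate. When no pair of communities can be separated this is excluded by known results, see Section \ref{PP}. When only some pairs can be separated, we leave it open.
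\end{remark}

\subsection{The number of communities}\label{O}

Let $\hat q_n$ be the smallest maximizer, over all integers $k\ge1$, of
$$\max_{\theta\in\Theta_k}\log L_\theta-2k^3\log n .$$
A penalty of this order is used by \citet{CL20} for growing degrees.

\begin{corollary}\label{order}
Under (A1), $\PP_{\theta^*}(\hat q_n=q)\to1$. Hence the maximum likelihood estimator over $\Theta_{\hat q_n}$ converges at rate $n^{-1/2}$.
\end{corollary}

\section{Examples of block models}\label{E}

In this section $p$ and $W$ have positive entries. A partition of $[q]$ is \emph{equitable} if, for each of its cells $J$, the function $a\mapsto\sum_{b\in J}W_{ab}p_b$ is constant on every cell. The partition into singletons is always equitable. The partition with one cell is equitable when all mean degrees $\sum_bW_{ab}p_b$ are equal. The next result shows that communities can remain unseparated only within the cells of an equitable partition.

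\begin{proposition}\label{equitable}
Let $0<t<t'$. For every sequence of integers $n\to\infty$ there are a subsequence and an equitable partition such that, along the subsequence,
\begin{itemize}
\item $\rho_n(t\theta,\chi_{ab})\to0$ if $a$ and $b$ lie in the same cell,
\item $\liminf\rho_n(t'\theta,\chi_{ab})>0$ if they lie in different cells.
\end{itemize}
\end{proposition}

\subsection{Models without intermediate equitable partition}

Call $\theta$ \emph{primitive} if it has no equitable partition with $k$ cells for $1<k<q$. Every model with two communities is primitive.

\begin{corollary}\label{primitive}
Let $\theta$ be primitive. Then $t_s(\theta)=t_w(\theta)$. If the mean degrees are not all equal, then $t_s(\theta)=0$. The equality $t_s(\theta)=0$ also holds for every $\theta$ whose mean degrees are pairwise distinct.
\end{corollary}

Let $\lambda_1>|\lambda_2|\ge\cdots$ be the eigenvalues of $\mathrm{diag}(p)W$. \citet{AS18} prove that if $\lambda_2^2>\lambda_1$, then some set computed from $G$ contains, with probability tending to one, fractions of two communities that differ by a fixed positive amount. Thus $t_w(\theta)\le\lambda_1/\lambda_2^2$. In a primitive model, the single inequality $\lambda_2^2>\lambda_1$ therefore makes the whole parameter $\sqrt n$-estimable, including the eigenvalues below the Kesten--Stigum threshold.

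\subsection{The planted partition model}\label{PP}

Let $p$ be uniform, and let $W$ equal $\alpha$ on the diagonal and $\beta\ne\alpha$ elsewhere. By symmetry, $\rho_n(t\theta,\chi_{ab})$ is the same for all $a\ne b$, so that $t_s=t_w$. Theorem \ref{main} therefore applies everywhere above the information-theoretic threshold, for every $q$ and either sign of $\alpha-\beta$. This includes the regions below the Kesten--Stigum threshold found by \citet{BMNN16}, \citet{AS18} and \citet{CKPZ18}.

For $q=2$ we obtain the rate $n^{-1/2}$ whenever $(\alpha-\beta)^2>2(\alpha+\beta)$. Under the opposite strict inequality, \citet{MNS15} show that consistent estimation is impossible. More generally, \citet{MSS25} prove that an SBM with equal mean degrees, strictly below the density at which weak recovery becomes possible along some subsequence, cannot be tested against the Erd\H os--R\'enyi graph with vanishing errors. In that regime no estimator is consistent under both laws. These facts are not used in our proofs.

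\subsection{Estimation in polynomial time}

The maximum likelihood estimator may be hard to compute. The estimator of Proposition \ref{pilot} can instead be started from any algorithm for weak recovery.

\begin{proposition}\label{poly}
Fix $q$, $M$, $t\in(0,1)$ and a polynomial-time algorithm that maps a graph to a set $S^\circ$ of vertices. There is a randomized polynomial-time estimator $T_n$, depending only on these data, with the following property. Suppose that $\theta^*$ is primitive, that $W^*$ is invertible, and that for some $c>0$,
$$\PP_{t\theta^*}\Big(\max_{a\ne b}\Big|\frac1n\sum_{v\in S^\circ}\chi_{ab}(\sigma_v)\Big|\ge c\Big)\to1 .$$
Then $\sqrt n\,d(T_n,\theta^*)$ is bounded in $\PP_{\theta^*}$-probability.
\end{proposition}

\appendix
\section{Proofs of key results}\label{key}

Throughout, $n_a$ is the number of vertices with label $a$.

\subsection*{Proof of Lemma \ref{ratio}}

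For $a\le b$, let $m_{ab}$ be the number of pairs of vertices with labels $a$ and $b$, and let $Y_{ab}$ be the number of edges among them. Then
\begin{equation}\label{complete}
\log P_\theta(\sigma,G)=\sum_an_a\log p_a+\sum_{a\le b}\Big[Y_{ab}\log\frac{W_{ab}}n+(m_{ab}-Y_{ab})\log\Big(1-\frac{W_{ab}}n\Big)\Big].
\end{equation}
This is concave in $\theta$, so it lies below its tangent at $\theta'$. As $\sum_a(p_a-p'_a)=0$, we get for $\theta\in B$ and $n\ge2M$
$$\log\frac{P_\theta(\sigma,G)}{P_{\theta'}(\sigma,G)}\le K\sum_a\frac{|n_a-np'_a|}{(np'_a)^{1/2}}+2K\sum_{a\le b}\frac{|Y_{ab}-m_{ab}W'_{ab}/n|}{(nW'_{ab})^{1/2}}.$$
Under $\PP_{\theta'}$, each fraction has the form $|Z-\EE Z|/\sqrt\mu$, where $Z$ is binomial, $\EE Z\le\mu$ and $\mu\ge1/K$. In the second sum this holds conditionally on $\sigma$. Since $\EE e^{\lambda(Z-\EE Z)}\le\exp(\mu(e^\lambda-1-\lambda))$ for all real $\lambda$, each fraction has uniformly bounded exponential moments of every fixed order. H\"older's inequality gives the first claim.

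The function $\phi(g)=\PP(E\,|\,G=g)$ does not depend on the parameter. The left side of \eqref{transfer} is at most
$$\sum_g\phi(g)\sup_{\theta\in B}L_\theta(g)\le\sum_{s,g}\phi(g)\sup_{\theta\in B}P_\theta(s,g)=\EE_{\theta'}\Big[\one_E\sup_{\theta\in B}\frac{P_\theta(\sigma,G)}{P_{\theta'}(\sigma,G)}\Big].$$
The Cauchy--Schwarz inequality concludes the proof.\qed

\subsection*{Proof of Proposition \ref{pilot}}

We need four lemmas and some notation. Give the pairs of vertices independent uniform marks in $[0,1]$. Let $G_s$ consist of the edges of $G$ with mark at most $s$, so that $(\sigma,G_s)$ has law $\PP_{s\theta}$ under $\PP_\theta$. Let $\mathcal G_s$ be generated by $G_s$, the marks of its edges and any further independent auxiliary variables. Given $(\sigma,G_s)$ these marks are independent and uniform on $[0,s]$. A $\mathcal G_s$-measurable set is therefore a randomized function of $G_s$.

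Fix $\delta\in(0,1)$. The \emph{layer} $(s,s+\delta]\subset[0,1]$ is the set of edges of $G$ whose marks lie in this interval. For $S\subset[n]$, put
$$N_a(S)=\frac1n\#\{v\in S:\sigma_v=a\},\qquad z_a(S)=\delta\sum_bW_{ab}N_b(S)\in[0,M].$$
Given a layer, let $S^{(i)}$ be the set of vertices joined by this layer to exactly $i$ vertices of $S$. Let $e(S,S')$ be $1/n$ times the number of ordered pairs in $S\times S'$ joined by the layer. Finally let $\varphi_i(z)=e^{-z}z^i/i!$.

\begin{lemma}\label{layer}
Let $S,S'$ be $\mathcal G_s$-measurable, and use the layer $(s,s+\delta]$. For all $\theta\in\Theta$, all $a,i$ and $0<R\le\sqrt n$, each of
$$\big|N_a(S^{(i)})-p_a\varphi_i(z_a(S))\big|,\qquad\Big|e(S,S')-\delta\sum_{a,b}W_{ab}N_a(S)N_b(S')\Big|$$
exceeds $R/\sqrt n$ with $\PP_\theta$-probability at most $Ce^{-cR^2}$, where $c,C$ depend only on $q,M$.
\end{lemma}

\begin{proof}
Outside an event of probability $Ce^{-cR^2}$, the graph $G_s$ has at most $Mn$ edges and $|n_a/n-p_a|\le R/(2\sqrt n)$. Condition on $\sigma$ and $\mathcal G_s$, and assume these bounds. The pairs $uv$ belong to the layer independently, with probability $r_{uv}=0$ if $uv\in G_s$, and otherwise with probability
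$$r_{uv}=\frac{\delta W_{\sigma_u\sigma_v}}{n-sW_{\sigma_u\sigma_v}}=\frac{\delta W_{\sigma_u\sigma_v}}n+O(n^{-2}).$$
By Poisson approximation, the law of the number of neighbours of $v$ in $S$, in the layer, is within total variation distance $C(1+\deg_{G_s}v)/n$ of the Poisson law with mean $z_{\sigma_v}(S)$. Summing over $v$, the conditional mean of $nN_a(S^{(i)})$ is $n_a\varphi_i(z_a(S))+O(1)$. Likewise that of $ne(S,S')$ is $n\delta\sum_{a,b}W_{ab}N_a(S)N_b(S')+O(1)$.

Let $F$ be either of these two counts. Changing one pair changes $F$ by at most $2$. When the pairs are revealed one at a time, each increment of the martingale of $F$ is thus a centred Bernoulli variable times a predictable factor bounded by $2$. Using $e^y\le1+y+y^2$ for $|y|\le1$, we obtain, conditionally,
$$\EE e^{\lambda(F-\EE F)}\le\exp\Big(4\lambda^2\sum_{uv}r_{uv}\Big)\le e^{4Mn\lambda^2},\qquad|\lambda|\le1/2 .$$
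Chernoff's bound gives the result.
\end{proof}

The next lemma is a cavity argument. It says that two communities can be separated only if the difference between their rows of $W$ can be detected. Its proof uses the following inequality. If $G'$ is a function of $G$ and $Z$ is a bounded random variable, then
\begin{equation}\label{sign}
\frac1n\sum_v\EE_\theta\big|\EE_\theta[Z\psi(\sigma_v)\,|\,G']\big|\le2\|Z\|_\infty\,\rho_n(\theta,\psi).
\end{equation}
Indeed, the left side equals $\EE_\theta[Zn^{-1}\sum_v\epsilon_v\psi(\sigma_v)]$ for signs $\epsilon_v$ that are functions of $G'$, and we may split $\epsilon$ into its positive and negative parts.

\begin{lemma}\label{cavity}
Let $p$ be positive, and let $w_{ab}$ be the function $l\mapsto W_{al}-W_{bl}$. If $\rho_n(\theta,w_{ab})\to0$ along a sequence of integers $n$, then $\rho_n(\theta,\chi_{ab})\to0$ along that sequence.
\end{lemma}

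\begin{proof}
Write $\chi=\chi_{ab}$ and $w=w_{ab}$. The choice $x\equiv1$ shows that $a$ and $b$ have the same mean degree, which we call $\mu$. By the Cauchy--Schwarz inequality, it suffices to show that
$$I_{uv}=\EE_\theta[\chi(\sigma_u)\chi(\sigma_v)x_u(G)x_v(G)]\to0$$
uniformly in $u\ne v$ and in $x$.

Let $G'$ be $G$ without the edges at $v$. Let $Q_l(J)$ be the probability that the set of neighbours of $v$ is $J$, given $\sigma_v=l$ and the other labels. The label $\sigma_v$ is independent of $G'$ and of the other labels. Summing over its values gives
$$|I_{uv}|\le\sum_J\EE_\theta\big|\EE_\theta[\chi(\sigma_u)(Q_a(J)-Q_b(J))\,|\,G']\big|.$$
Fix an integer $K$. The expected degree given the labels is at most $M$, so the sets with $|J|>K$ contribute at most $C/K$. For $|J|=k\le K$ and $l\in\{a,b\}$,
$$Q_l(J)=n^{-k}\Big(e^{-\mu}\prod_{j\in J}W_{l\sigma_j}+O_K(\eta_n)\Big),\qquad\eta_n=\frac1n+\max_{l'}\Big|\frac{n_{l'}}n-p_{l'}\Big|,$$
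and $\EE_\theta\eta_n\to0$. Up to $o(1)$, the sets of size $k$ therefore contribute at most
$$n^{-k}\sum_{j_1,\dots,j_k\in[n]}\EE_\theta\Big|\EE_\theta\Big[\chi(\sigma_u)\Big(\prod_{i=1}^kW_{a\sigma_{j_i}}-\prod_{i=1}^kW_{b\sigma_{j_i}}\Big)\,\Big|\,G'\Big]\Big|.$$
The difference of products telescopes into $k$ terms. The $i$th is $w(\sigma_{j_i})$ times a bounded variable whose definition does not involve $j_i$. Applying \eqref{sign} to the sum over $j_i$ bounds the display by $C_K\rho_n(\theta,w)$. Thus $|I_{uv}|\le C/K+o(1)$ uniformly, and $K$ is arbitrary.
\end{proof}

For $z\in[0,M]^q$ put $A_i(p,z)=\sum_ap_a\varphi_i(z_a)$. For a sequence $A=(A_i)$, let $D_k(A)=\det\big((i+j)!\,A_{i+j}\big)_{0\le i,j<k}$. The Cauchy--Binet and Vandermonde formulas give
\begin{equation}\label{hankel}
D_k(A(p,z))=\sum_{I\subset[q],\,|I|=k}\ \prod_{a\in I}p_ae^{-z_a}\prod_{a,b\in I,\,a<b}(z_a-z_b)^2 .
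\end{equation}
We now turn separate advantages, each holding with positive probability, into a simultaneous advantage that holds with high probability.

\begin{lemma}\label{boost}
Let $p$ be positive, $t+\delta\le1$, and $I\subset[q]$ with $|I|=k\ge1$. Suppose that along a sequence of integers $n$, $\liminf\rho_n(t\theta,\chi_{ab})>0$ for all distinct $a,b\in I$. Then there are $\kappa>0$ and $\mathcal G_{t+\delta}$-measurable sets $S$ such that, along this sequence,
$$\PP_\theta\big(D_k(A(p,z(S)))\ge3\kappa\big)\to1 .$$
\end{lemma}

\begin{proof}
For $k=1$ any set works, so let $k\ge2$.

\emph{A list for each pair.} Fix $a<b$ in $I$. By Lemma \ref{cavity}, $\liminf\rho_n(t\theta,w_{ab})>0$. Hence there are $c_0>0$ and maps $x$ such that
$$\mathcal A=\Big\{(s,g):\ \Big|\frac1n\sum_vw_{ab}(s_v)x_v(g)\Big|\ge2c_0\Big\}$$
contains $(\sigma,G_t)$ with probability at least $c_0$. Let $F$ be the smallest number of labels and pairs that must be changed to bring $(\sigma,G_t)$ into $\mathcal A$.

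The Efron--Stein inequality gives $\mathrm{Var}(F\,|\,\sigma)\le Mn$. By coupling the edges at one vertex, changing one label changes $\EE[F\,|\,\sigma]$ by at most $1+M$. A second use of Efron--Stein gives $\mathrm{Var}\,F\le Cn$. Since $c_0(\EE F)^2\le\PP(F=0)(\EE F)^2\le\mathrm{Var}\,F$, we have $F\le n^{2/3}$ with probability tending to one.

Let $\mathcal L_{ab}$ be the list of the vectors $x(g)$, where $g$ differs from $G_t$ in at most $n^{2/3}$ pairs. It has at most $\exp(Cn^{2/3}\log n)$ members. With probability tending to one it contains a vector $x^{ab}$ with $|n^{-1}\sum_vw_{ab}(\sigma_v)x^{ab}_v|\ge c_0$.

\emph{Combining the lists.} Consider the compact set of square matrices $\zeta$, indexed by the pairs in $I$, with entries in $[-M,M]$ and diagonal entries at least $c_0$ in absolute value. No row of such a matrix vanishes. Hence some probability vector $\lambda$ makes all coordinates of $\zeta\lambda$ nonzero. By compactness, there are $c_1>0$ and a finite set $\Lambda$ of probability vectors such that, for each $\zeta$, some $\lambda\in\Lambda$ makes all these coordinates at least $c_1$ in absolute value.

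Form all convex combinations of one member of each list, with weights in $\Lambda$. Apply the preceding observation to $\zeta_{ab,a'b'}=n^{-1}\sum_vw_{ab}(\sigma_v)x_v^{a'b'}$. With probability tending to one, some combination $x$ satisfies
$$\Big|\frac1n\sum_vw_{ab}(\sigma_v)x_v\Big|\ge c_1\quad\text{for all }a<b\text{ in }I.$$
Round each combination $x$ to the set $\{v:\xi_v\le x_v\}$, where the $\xi_v$ are new independent uniform variables. This gives a $\mathcal G_t$-measurable list $\mathcal L$ of at most $\exp(Cn^{2/3}\log n)$ sets. By Hoeffding's inequality, with probability tending to one some $S\in\mathcal L$ has $|z_a(S)-z_b(S)|\ge\delta c_1/2$ for all $a<b$ in $I$. By \eqref{hankel}, this set has $D_k(A(p,z(S)))\ge4\kappa$ for a constant $\kappa>0$.

\emph{Selection.} Using the layer $(t,t+\delta]$, put $\hat A_i(S)=|S^{(i)}|/n$. Apply Lemma \ref{layer} with $R=n^{2/5}$ and take a union bound over $\mathcal L$. This shows that $\hat A_i(S)-A_i(p,z(S))\to0$ in probability, uniformly in $S\in\mathcal L$ and $i<2q$. A member of $\mathcal L$ that maximizes $D_k(\hat A(S))$ therefore has the required property.
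\end{proof}

The last lemma is the identifiability step. Let $m(\theta,z)$ be the vector with coordinates $A_i(p,z)$, $0\le i<2q$, and
$$B_{ij}(\theta,z)=\delta\sum_{a,b}p_a\varphi_i(z_a)\,W_{ab}\,p_b\varphi_j(z_b),\qquad0\le i,j<q.$$
For $\kappa>0$, let $\mathcal K_\kappa=\{(\theta,z)\in\Theta\times[0,M]^q:D_q(A(p,z))\ge\kappa\}$.

\begin{lemma}\label{inverse}
There is $C$ such that $d(\theta,\theta')\le C\|m(\theta,z)-m(\theta',z')\|_\infty$ for all $(\theta,z)$ and $(\theta',z')$ in $\mathcal K_\kappa$.
\end{lemma}

\begin{proof}
By \eqref{hankel}, the $p_a$ and the gaps $|z_a-z_b|$, $a\ne b$, are bounded away from zero on $\mathcal K_\kappa$. Permute the labels so that $z$ and $z'$ are increasing, which does not change $m$.

Put $y_a=p_ae^{-z_a}$, so that $i!\,A_i=\sum_ay_az_a^i$. Consider the map $(y,z)\mapsto(\sum_ay_az_a^i)_{0\le i<2q}$ on the open set $\{y>0,\ z_1<\dots<z_q\}$. It is injective, because a signed measure with at most $2q$ atoms vanishes if its moments of orders $0,\dots,2q-1$ do. A vector $(\dot y,\dot z)$ in the kernel of its differential satisfies
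$$\sum_a\big(\dot y_aQ(z_a)+y_a\dot z_aQ'(z_a)\big)=0$$
for all polynomials $Q$ of degree less than $2q$. By Hermite interpolation this vector is zero. The map is thus a diffeomorphism onto its image, and its inverse is Lipschitz on compact sets. This bounds $p-p'$ and $z-z'$ as required.

Finally $B=\delta V^\top WV$, where $V=(p_a\varphi_i(z_a))_{a\in[q],\,0\le i<q}$. By Vandermonde's formula, $|\det V|$ is bounded away from zero. Hence $W=\delta^{-1}(V^\top)^{-1}BV^{-1}$ satisfies the same bound.
\end{proof}

We can now prove Proposition \ref{pilot}. Choose $t\in(t_s(\theta^*),1)$ and $\delta=(1-t)/3$. Apply Lemma \ref{boost} to $\theta^*$ with $I=[q]$. This fixes $\kappa$ and a rule that produces $S$, and we use this same rule under every $\PP_\theta$.

Compute the sets $S^{(i)}$ with the layer $(t+\delta,t+2\delta]$, and put $\hat A_i=|S^{(i)}|/n$. Compute $\hat B_{ij}=e(S^{(i)},S^{(j)})$ with the layer $(t+2\delta,1]$. By Lemma \ref{layer}, the vector $\hat m=(\hat A,\hat B)$ satisfies
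\begin{equation}\label{moments}
\sup_{\theta\in\Theta}\PP_\theta\big(\|\hat m-m(\theta,z(S))\|_\infty>R/\sqrt n\big)\le Ce^{-cR^2},\qquad0<R\le\sqrt n,
\end{equation}
where $z(S)$ is computed with the matrix $W$ of $\theta$.

Let $\mathcal C_n=\{D_q(\hat A)\ge2\kappa\}$, and let $(\tilde\theta_n,\tilde z)$ minimize $\|\hat m-m(\cdot)\|_\infty$ over the nonempty compact set $\mathcal K_\kappa$. Lemma \ref{boost} and \eqref{moments} give $\PP_{\theta^*}(\mathcal C_n)\to1$.

Suppose that $\mathcal C_n$ occurs and that $\|\hat m-m(\theta,z(S))\|_\infty\le R/\sqrt n\le\epsilon_0$, for a small constant $\epsilon_0$. Since $D_q$ is a polynomial, $(\theta,z(S))\in\mathcal K_\kappa$. Minimality gives $\|m(\tilde\theta_n,\tilde z)-m(\theta,z(S))\|_\infty\le2R/\sqrt n$, so $d(\tilde\theta_n,\theta)\le CR/\sqrt n$ by Lemma \ref{inverse}. With \eqref{moments}, this proves the claimed bound for $R\le c\sqrt n$. As $d$ is bounded, it extends to all $R$ after changing the constants.\qed

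\subsection*{Proof of Theorem \ref{main}}

\emph{Part a).} Apply \eqref{transfer} with $\theta'=\theta^*$, $B=\{\theta_n\}$, $\theta^\circ=\theta_n$ and $E=\mathcal C_n^c$. This shows that $\PP_{\theta_n}(\mathcal C_n)\to1$. By Proposition \ref{pilot}, the event
$$E=\mathcal C_n\cap\{\sqrt n\,d(\tilde\theta_n,\theta_n)\le R/2\}$$
then has $\PP_{\theta_n}$-probability at least $1-Ce^{-cR^2}-o(1)$. Here and below the constants do not depend on $h$. We may assume that $R$ exceeds a large constant.

Divide $\Theta$ into cells according to the integers $\lfloor(n\theta_j)^{1/2}\rfloor$. In each cell $B$ pick a point $\theta$, and put $\theta_B=(1-1/n)\theta+\theta^*/n$. Then $\theta_{B,j}\ge\max(\theta_j/2,c/n)$. Every $\theta''\in B$ satisfies
$$|\theta''_j-\theta_{B,j}|\le2(\theta_j/n)^{1/2}+C/n\le C(\theta_{B,j}/n)^{1/2}.$$
Thus Lemma \ref{ratio} applies to $B$ and $\theta_B$, with the same $K$ for all cells.

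Let $r_B=\sqrt n\,d(\theta_B,\theta_n)$, and let $\ell$ be the number of coordinates. For $r\ge1$, at most $Cr^\ell$ cells have $r_B\le r$. For $r\le c\sqrt n$, this holds because the square roots of the coordinates are Lipschitz near $\theta^*$ and its permutations. For larger $r$, it holds because there are at most $Cn^{\ell/2}$ cells.

Let $B$ meet $\{\sqrt n\,d(\cdot,\theta_n)\ge R\}$. Then $r_B\ge3R/4$, and $\sqrt n\,d(\cdot,\theta_n)\le2r_B$ on $B$. On $E$ we have $\sqrt n\,d(\tilde\theta_n,\theta_B)\ge r_B/3$. Proposition \ref{pilot} gives $\PP_{\theta_B}(E)\le Ce^{-4c_2r_B^2}$ for a constant $c_2>0$. By \eqref{transfer} and Markov's inequality,
$$\PP_{\theta_n}\Big(E,\ \sup_{\theta\in B}L_\theta>e^{-c_2r_B^2}L_{\theta_n}\Big)\le Ce^{-c_2r_B^2}.$$
The sum of these bounds over such cells is at most $Ce^{-cR^2}$. This proves \eqref{quad}.

\emph{Parts b) and c).} For $\theta$ near $\theta^*$, the Kullback--Leibler divergence of $P_{\theta^*}$ from $P_\theta$ is at most $Cn\|\theta-\theta^*\|_\infty^2$, by \eqref{complete}. The same bound holds for the laws of $G$. Let $U$ be the ball of small radius $\eta$ around $\theta^*$, and let $\bar L=\pi(U)^{-1}\int_UL_\theta\,\pi(d\theta)$. Convexity gives $\EE_{\theta^*}\log(L_{\theta^*}/\bar L)\le Cn\eta^2$. The negative part of this logarithm is at most $\bar L/L_{\theta^*}$, which has mean one. Hence, for $y>0$,
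\begin{equation}\label{evidence}
\PP_{\theta^*}\Big(\int\frac{L_\theta}{L_{\theta^*}}\,\pi(d\theta)<\pi(U)e^{-y}\Big)\le\frac{Cn\eta^2+1}y .
\end{equation}

By part a) with $h=0$, with probability tending to one the integral of $L_\theta/L_{\theta^*}$ over $\{d(\cdot,\theta^*)>\epsilon\}$ is at most $e^{-cn\epsilon^2}$. Take $y=cn\epsilon^2/2$ in \eqref{evidence}, let $n\to\infty$, and then let $\eta\to0$. This proves b).

For c), let $\ell_0$ be the dimension of $\Theta$. By \eqref{quad} and (A2), with probability tending to one the integral over $\{\sqrt n\,d(\cdot,\theta^*)>R_n\}$ is at most $Cn^{-\ell_0/2}e^{-cR_n^2/2}$. Take $\eta=n^{-1/2}$ and $y=R_n$ in \eqref{evidence}. Since $\pi(U)\ge cn^{-\ell_0/2}$, the result follows.\qed

\subsection*{Proof of Theorem \ref{converse}}

Choose $t\in(1,t_s(\theta^*))$. There are $a\ne b$ and a subsequence along which $\rho_n(t\theta^*,\chi)\to0$, where $\chi=\chi_{ab}$. Let $h=(0,\chi\chi^\top)$ and $\theta(s)=\theta^*+sh$, for $0\le s\le H/\sqrt n$. Lemma \ref{ratio}, with $tM$ in place of $M$, and the Cauchy--Schwarz inequality give
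\begin{equation}\label{near}
\sup_s\rho_n(t\theta(s),\chi)\le C\rho_n(t\theta^*,\chi)^{1/2}\to0 .
\end{equation}

Draw $(\sigma,G^+)$ from $\PP_{t\theta(s)}$, and obtain $G$ by keeping each edge of $G^+$ with probability $1/t$. Then $G$ has its law under $\theta(s)$. Fix a set $\mathcal A$ of graphs, and let $f(G^+)=\PP(G\in\mathcal A\,|\,G^+)$. The function $f$ does not depend on $s$. For a pair $uv$, put $\nabla_{uv}f=f(G^+\cup\{uv\})-f(G^+\setminus\{uv\})$.

Given $G^+$, the indicators that its edges are kept are independent, with variance $t^{-1}(1-t^{-1})$. The covariance of the indicator of $uv$ with $\one_{\mathcal A}(G)$ is $(1-t^{-1})\nabla_{uv}f$. Bessel's inequality therefore gives
$$\sum_{uv\in G^+}(\nabla_{uv}f)^2\le\frac1{t-1}.$$
The variable $\nabla_{uv}f$ does not depend on whether $uv$ is an edge. Given $\sigma$ and the other pairs, $uv$ is an edge of $G^+$ with probability at least $c/n$. It follows that
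\begin{equation}\label{energy}
\sum_{u<v}\EE(\nabla_{uv}f)^2\le Cn .
\end{equation}

Given $\sigma$, the mean of $f(G^+)$ is multilinear in the edge probabilities. Differentiating it, which is Russo's formula, we get
$$\frac d{ds}\PP_{\theta(s)}(G\in\mathcal A)=\frac tn\sum_{u<v}\EE[\chi(\sigma_u)\chi(\sigma_v)\nabla_{uv}f]=\frac tn\sum_{u<v}\EE[k_{uv}\nabla_{uv}f],$$
where $k_{uv}=\EE[\chi(\sigma_u)\chi(\sigma_v)\,|\,G^+]$. The $k_{uv}$ are bounded, so \eqref{sign} with $Z=\chi(\sigma_u)$ gives
$$\sum_{u<v}\EE k_{uv}^2\le Cn^2\rho_n(t\theta(s),\chi).$$
By \eqref{energy} and the Cauchy--Schwarz inequality, the derivative is at most $C(n\rho_n(t\theta(s),\chi))^{1/2}$ in absolute value. By \eqref{near} this is $o(\sqrt n)$, uniformly in $s$ and $\mathcal A$. Integrating over $[0,H/\sqrt n]$ proves the first claim.

Suppose that the parameter is $\sqrt n$-estimable at $\theta^*$, and choose $R$ for which the supremum in the definition is less than $1/3$. A permutation of the labels either fixes $\theta^*$ or moves it by a fixed positive distance, and it preserves the norm of $h$. For large $n$ we therefore have $\sqrt n\,d(\theta^*+Hh/\sqrt n,\theta^*)=H\|h\|_\infty$. If $H\|h\|_\infty>2R$, the event $\{\sqrt n\,d(T_n,\theta^*)<R\}$ eventually has probability above $2/3$ under $\theta^*$ and below $1/3$ under $\theta^*+Hh/\sqrt n$. This contradicts the first claim. The case $t_s(\theta^*)<1$ is Theorem \ref{main} a).\qed

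\section{Other proofs}\label{other}

\subsection*{Proof of Corollary \ref{order}}

A parameter with fewer than $q$ communities gives the same law as a point of $\Theta$ with some $p_a=0$. That point is at distance at least $\min_ap^*_a$ from $\theta^*$. By \eqref{quad}, with probability tending to one all such parameters have likelihood at most $e^{-cn}L_{\theta^*}$. Hence $\PP_{\theta^*}(\hat q_n<q)\to0$.

Let $k>q$. By \eqref{complete}, $P_\theta(s,g)$ depends on $(s,g)$ only through the counts $n_a$ and $Y_{ab}$. These take at most $(n+1)^kn^{k(k+1)}\le n^{k^2+3k}$ values. The configurations with given counts share a maximizer $\theta\in\Theta_k$, under which their total probability is at most one. Therefore
$$\sum_g\max_{\theta\in\Theta_k}L_\theta(g)\le\sum_{s,g}\max_{\theta\in\Theta_k}P_\theta(s,g)\le n^{k^2+3k}.$$
If $\hat q_n=k$, then $\max_{\Theta_k}L_\theta\ge n^{2(k^3-q^3)}L_{\theta^*}$. Since $k^3-q^3\ge3k^2-3k+1$, Markov's inequality gives $\PP_{\theta^*}(\hat q_n=k)\le n^{-5k^2+9k-2}\le n^{-k}$. The sum over $k>q$ tends to zero.\qed

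\subsection*{Proof of Proposition \ref{equitable}}

Rescaling $W$, we may assume that $t'=1$. Let $\delta=(1-t)/(3q)$ and $t_j=t+j\delta$ for $0\le j\le3q$. Pass to a subsequence along which all the $\rho_n(t_j\theta,\chi_{ab})$ converge.

The map $\psi\mapsto\rho_n(t_j\theta,\psi)$ is a seminorm, and $\chi_{al}=\chi_{ab}+\chi_{bl}$. Having limit zero is therefore an equivalence relation on $[q]$, and it defines a partition $\mathcal P_j$. Each $\mathcal P_{j+1}$ refines $\mathcal P_j$, and at most $q-1$ refinements are strict. Thus $\mathcal P_j=\mathcal P_{j+3}=:\mathcal P$ for some $j$. By monotonicity, $\mathcal P$ has the two stated properties. It remains to show that it is equitable.

Let $\mathcal P$ have $k$ cells, and let $a,b$ lie in one cell. Let $S'$ be any $\mathcal G_{t_i}$-measurable set with $i\le j+2$, and compute $S'^{(0)}$ with the layer $(t_i,t_{i+1}]$. By Lemma \ref{layer},
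$$\frac1n\sum_{v\in S'^{(0)}}\chi_{ab}(\sigma_v)=e^{-z_a(S')}-e^{-z_b(S')}+o_P(1).$$
The left side tends to zero in mean, since $\rho_n(t_{j+3}\theta,\chi_{ab})\to0$. Hence
\begin{equation}\label{flat}
z_a(S')-z_b(S')=o_P(1).
\end{equation}

Apply Lemma \ref{boost} at $t_j$, with one label from each cell. It gives a $\mathcal G_{t_{j+1}}$-measurable set $S$. By \eqref{hankel}, with probability tending to one $z(S)$ has $k$ coordinates at mutual distances at least $c$. By \eqref{flat}, $z(S)$ equals some $\zeta_J+o_P(1)$ on each cell $J$. The $k$ values $\zeta_J\in[0,M]$ are therefore at mutual distances at least $c/2$, with probability tending to one.

Compute the $S^{(i)}$ with the layer $(t_{j+1},t_{j+2}]$. Applying \eqref{flat} to $S^{(i)}$ and using Lemma \ref{layer}, we find
$$\sum_{J\in\mathcal P}\varphi_i(\zeta_J)\sum_{l\in J}(W_{al}-W_{bl})p_l=o_P(1),\qquad0\le i<k .$$
With probability tending to one, the matrix $(\varphi_i(\zeta_J))$ has a bounded inverse. The inner sums are constants, so they vanish.\qed

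\subsection*{Proof of Corollary \ref{primitive}}

Let $0<t<t'<t_s(\theta)$. Along some sequence, $\rho_n(t'\theta,\chi_{ab})\to0$ for some $a\ne b$. Proposition \ref{equitable} gives an equitable partition in which $a$ and $b$ share a cell, so they have the same mean degree. This is impossible if the mean degrees are pairwise distinct, and then $t_s(\theta)=0$.

If $\theta$ is primitive, the partition has one cell. All mean degrees are then equal, which proves the second claim. Moreover $\max_{a\ne b}\rho_n(t\theta,\chi_{ab})\to0$ along a subsequence, so $t\le t_w(\theta)$. This proves $t_s\le t_w$, and the reverse inequality holds by definition.\qed

\subsection*{Proof of Proposition \ref{poly}}

Compute $S^\circ$ from $G_t$, and divide $(t,1]$ into $q+3$ layers of equal width $\delta$. Call $f(S)=(N_a(S)/p^*_a)_a$ the profile of $S$. Then $z(S)=\delta Tf(S)$, where $T=W^*\mathrm{diag}(p^*)$ is invertible. With probability tending to one, $f(S^\circ)$ lies in a fixed compact set $\mathcal F$ of nonconstant nonnegative vectors.

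A \emph{recipe} builds a set from $S^\circ$ and $[n]$ by finitely many operations of two kinds:
\begin{itemize}
\item round a rational convex combination of indicators of sets already built, using new uniform variables;
\item replace $S$ by $S^{(i)}$, using one of the first $q$ layers that comes after all those used to build $S$.
\end{itemize}
By Hoeffding's inequality and Lemma \ref{layer}, the output of a fixed recipe has profile $\Phi(f(S^\circ))+o_P(1)$. Here $\Phi$ is a continuous map, composed of convex combinations and of the coordinatewise maps $g\mapsto\varphi_i(\delta Tg)$.

Fix $f\in\mathcal F$. We claim that some recipe makes the coordinates of $T\Phi(f)$ distinct. Let $V_0$ be the span of $f$ and the constant vector. Suppose that $V_j$ has a basis of values $\Phi(f)$ of recipes that use only the first $j$ layers. Avoiding finitely many hyperplanes, choose a rational convex combination $g$ of this basis such that every vector in $TV_j$ is constant on the level sets of $Tg$. Let $U_j$ be the space of vectors that are constant on these level sets. By Vandermonde's formula, $U_j$ is spanned by the vectors $\varphi_i(\delta Tg)$, $i<q$. So $V_{j+1}=V_j+U_j$ has a basis of the same kind.

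Since $\dim V_0=2$, we have $U_j\subset V_j$ for some $j\le q-2$. Then $TU_j\subset TV_j\subset U_j$, which says that the level sets of $Tg$ form an equitable partition. It has at least $\dim TV_j\ge2$ cells. By primitivity its cells are singletons, and this proves the claim.

By continuity and compactness, there are $c>0$ and finitely many recipes such that, for every $f\in\mathcal F$, one of them makes the coordinates of $T\Phi(f)$ at least $c$ apart. Enumerate all recipes by length and run the first $\lfloor\log n\rfloor$ of them. Use layer $q+1$ to select the output $S$ that maximizes $D_q(\hat A(S))$. As in the last step of Lemma \ref{boost}, there is $\kappa>0$ such that $D_q(A(p^*,z(S)))\ge3\kappa$ with probability tending to one.

Compute $\hat m$ with the last two layers, as in the proof of Proposition \ref{pilot}. Let $(T_n,\tilde z)$ minimize $\|\hat m-m(\cdot)\|_\infty$ over a grid of mesh $1/n$ in $\Theta\times[0,M]^q$. All these steps take polynomial time. By \eqref{moments}, $m(T_n,\tilde z)-m(\theta^*,z(S))=O_P(n^{-1/2})$. Both points thus lie in $\mathcal K_\kappa$ with probability tending to one, and Lemma \ref{inverse} concludes the proof.\qed

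\end{document}
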